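\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=26mm,vmargin={30mm,35mm}]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\dv}{\,\mathrm{dvol}}
\newcommand{\Lie}{\mathsf{Lie}}
\newcommand{\CK}{\mathsf{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
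\newcommand{\cA}{\mathcal{A}}
\newcommand{\Sz}{\mathbb{S}_0}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}

\title{A convergent Hamiltonian finite element method for the nonlinear Einstein equations with exact discrete constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an arbitrary-order finite element method for the full Einstein vacuum equations on a closed three-manifold.
The method is the Galerkin discretisation of the Einstein--Hilbert action in a gauge of York type.
It is a finite-dimensional Hamiltonian system, and the weak forms of the nonlinear Hamiltonian and momentum constraints hold exactly at all times.
We prove convergence with the optimal order $h^k$ for every degree $k\ge1$, on unstructured meshes and without smallness of the data, as long as the solution is smooth and the gauge is admissible.
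Every smooth initial datum with constant mean curvature and nonzero second fundamental form has an admissible gauge on some time interval.
The result extends to a fully discrete symplectic scheme.
For spacetimes that approach the Milne model, the error estimate of the semi-discrete scheme is uniform over the whole infinite future.
\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, orientable three-manifold and $I$ a time interval.
A Lorentzian metric on $I\times M$ with spacelike slices has the form
\[
-N^2dt^2+g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),
\]
and its slices have second fundamental form $K=-(2N)^{-1}(\partial_tg-\Lie_\beta g)$.
The metric solves the Einstein vacuum equations when it is a critical point of the Einstein--Hilbert action \cite{ADM}
\begin{equation}\label{eq:EH}
\int_I\int_M N\left(|K|_g^2-(\tr_gK)^2+R_g\right)\dv_g\,dt,
\end{equation}
where $R_g$ is the scalar curvature.
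Varying the lapse $N$ and the shift $\beta$ gives the constraints
\begin{equation}\label{eq:constraints}
R_g+(\tr_gK)^2-|K|_g^2=0,\qquad \DIV_g\big(K-(\tr_gK)g\big)=0.
\end{equation}
We construct a discretisation that keeps the variational structure \eqref{eq:EH} and the constraints \eqref{eq:constraints}, and we prove that it converges.

This problem is one of the main motivations for discretising complexes of tensor fields.
Linearised about flat space, the first constraint reads $\DIV\DIV(\delta g-(\tr\delta g)\mathrm{Id})=0$, and the linearised Einstein--Bianchi system is a wave equation for the Hessian or divdiv complex \cite{QB,HLM}.
Our starting point is the work of Di Pietro and Hanot \cite{DH}, who built a discrete divdiv complex on polyhedral meshes and proved the convergence of a scheme for a linear problem.
Discrete versions of other complexes of the same family \cite{AH} can be found in \cite{DDHL,HL}.
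In these constructions, constraints are preserved because two linear operators compose to zero.
For \eqref{eq:constraints} the corresponding mechanism is invariance under diffeomorphisms, which a finite element space does not have.

Several structure-preserving schemes have been proposed for the nonlinear equations.
The oldest is Regge calculus \cite{Regge}, which has a constrained $3+1$ version \cite{FJ}.
For it, the approximation of the curvature of a given metric \cite{CMS,GN} and the linearisation \cite{Chr,Li} have been analysed.
Other variational schemes appear in \cite{DGP,Zum}, a fully constrained formulation in \cite{BGGN}, and a polytopal scheme in \cite{OQ}.
The closest to ours is that of Richter and Lubich \cite{RL}, who impose a spatial gauge condition and the momentum constraint within a symplectic integrator.
To our knowledge, none of these schemes has been proved to converge for the nonlinear evolution problem.
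Convergence theory is available for hyperbolic reformulations (see \cite{ST}, and \cite{Mak} for finite elements applied to quasilinear waves), but these do not preserve \eqref{eq:constraints} after discretisation.

The scheme below is Hamiltonian, satisfies the weak form of \eqref{eq:constraints} exactly, and inherits the monotonicity law of Fischer and Moncrief \cite{FM} (Theorem~\ref{thm:structure}).
It converges with optimal order, starting from the lowest degree, with or without time discretisation (Theorem~\ref{thm:error}).
For spacetimes that approach the Milne model, the error is bounded uniformly in time (Theorem~\ref{thm:milne}).

The continuous formulation is classical.
We prescribe the mean curvature and split off a conformal factor, as in York \cite{York72} and in the conformal thin sandwich equations \cite{PY}, and we use transverse-traceless coordinates as in \cite{ADM}.
The proof combines the relative energy method \cite{Daf,GLT} with a compactness argument in the style of Schatz \cite{Schatz}.
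The difficulty is that the energy of \eqref{eq:EH} is indefinite and becomes positive only on the constraint set.
We show that, in suitable variables, the \emph{discrete} constraints are enough to restore positivity.
This rests on an algebraic fact of dimension three: the principal part of the second variation of the total scalar curvature is a cofactor matrix, and so depends on the metric only through a scalar factor.

The results concern closed slices and smooth solutions, and integrals are assumed to be computed exactly.
For general data they hold as long as the gauge remains admissible.
The scheme uses conforming spaces and solves elliptic equations at each step; we make no claim about Regge calculus itself.

Section~\ref{sec:setting} introduces the gauge, the Lagrangian and the discrete spaces.
Section~\ref{sec:scheme} states the scheme and the main results.
Sections~\ref{sec:stability}, \ref{sec:error} and \ref{sec:milne} contain the linear stability analysis, the error estimate and the long-time estimate.
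The existence of admissible gauges and of discrete spaces is proved in the appendices.

\section{Setting}\label{sec:setting}

\subsection{Notation}

Fix a smooth Riemannian metric $b$ on $M$.
Traces, norms, $\nabla$, $\DIV$, $\dev$ (the trace-free part) and integrals refer to $b$ unless another metric is indicated.
We write $(\cdot,\cdot)$ for the $L^2$-product and $\norm{\cdot}_0$, $\norm{\cdot}_1$, $\norm{\cdot}_\infty$ for the norms of $L^2$, $H^1$, $L^\infty$.
The bundle of trace-free symmetric covariant two-tensors is $\Sz$.

For a one-form $\mu$, set $\CK\mu:=\dev\sym\nabla\mu$.
The kernel $\mathcal K$ of $\CK$ consists of the conformal Killing forms.
It is finite-dimensional, and it is trivial if $b$ is hyperbolic or generic \cite{BCS}.
Let
\[
W:=\{w\in H^1(T^*M): w\perp_{L^2}\mathcal K\},\quad
Z^0:=\{z\in L^2(\Sz):\DIV z=0\},\quad Z:=Z^0\cap H^1 .
\]
Since $\DIV\CK$ is elliptic, $\norm{\mu}_1\le C\norm{\CK\mu}_0$ on $W$, the space $Z^0$ is the orthogonal complement of $\CK W$, and its smooth elements are dense in it \cite{York73}.

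For a metric $\gamma$, let $\Gamma^k_{ij}:=\frac12\gamma^{kl}(\nabla_i\gamma_{jl}+\nabla_j\gamma_{il}-\nabla_l\gamma_{ij})$ and
\[
V^k:=\gamma^{ij}\Gamma^k_{ij}-\gamma^{ki}\Gamma^j_{ij},\qquad
\cG:=\gamma^{ij}\big(\Gamma^k_{jl}\Gamma^l_{ik}-\Gamma^k_{kl}\Gamma^l_{ij}\big).
\]
Then $R_\gamma=\DIV_\gamma V+\cG+\tr_\gamma\mathrm{Ric}_b$.
As in \cite{LL}, if $\gamma\in H^1\cap L^\infty$ is uniformly positive and $F\in H^1\cap L^\infty$, we define
\begin{equation}\label{eq:R}
\langle R_\gamma,F\rangle:=\int_M\big[F(\cG+\tr_\gamma\mathrm{Ric}_b)-V\cdot\nabla F\big]\dv_\gamma .
\end{equation}
For smooth fields this equals $\int_MFR_\gamma\dv_\gamma$.

The notation $x\lesssim y$ means $x\le Cy$ with $C$ independent of the mesh size and of the time step.

\subsection{Gauge}

The \emph{gauge data} are $b$, a smooth function $\tau$ on $I\times M$, and a smooth time-dependent symmetric tensor $\bar\gamma$ with $\tr\bar\gamma=3$.
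Write $g=e^{2\varphi}\gamma$ with $\tr\gamma=3$.
We describe the spacetime metric by $U=(z,w,\nu,\alpha)$, where
\begin{equation}\label{eq:variables}
z:=\gamma-\bar\gamma,\qquad w:=\gamma(\beta,\cdot),\qquad \nu:=\log N,\qquad \alpha:=\nu+\varphi .
\end{equation}
The gauge conditions are
\begin{equation}\label{eq:gauge}
\tr_gK=\tau,\qquad z(t)\in Z,\qquad w(t)\in W .
\end{equation}
Let $A:=\dev_gK$, and let $\Pi_\gamma\Theta:=\Theta-\frac13(\tr\Theta)\gamma$ be the projection onto $\Sz$ along $\gamma$.
Deforming a slice with lapse $F$ and shift $\beta'=\gamma^{-1}w'$ changes $\tr_gK$ and $\gamma$, to first order, by
\[
\cJ(F,w'):=-\Delta_gF+|K|_g^2F+\beta'\cdot\nabla\tau,\qquad
\cD(F,w'):=\Pi_\gamma\big(\Lie_{\beta'}\gamma-2Fe^{-2\varphi}A\big).
\]

\begin{definition}[Admissible solution]
A smooth vacuum solution on $I\times M$ is \emph{admissible} if it satisfies \eqref{eq:gauge} and, for all $t\in I$:
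\begin{itemize}
\item[(H1)] the only $(F,w')\in H^1\times W$ with $\cJ(F,w')=0$ and $\DIV\cD(F,w')=0$ is zero;
\item[(H2)] $|\beta|_g<(\lambda_1/\lambda_3)N$ on $M$, where $\lambda_1\le\lambda_2\le\lambda_3$ are the eigenvalues of $\gamma$ relative to $b$.
\end{itemize}
\end{definition}

Condition (H1) says that the gauge determines the lapse and the shift.
Where $\gamma=b$, condition (H2) says that $\partial_t$ is timelike.
Neither restricts the size of the curvature, as the next result shows.

\begin{proposition}[Existence of admissible gauges]\label{prop:gauge}
Let $(g_0,K_0)$ be a smooth solution of \eqref{eq:constraints} with constant mean curvature $t_0$ and $K_0\not\equiv0$.
Let $N_0$ solve $-\Delta_{g_0}N_0+|K_0|_{g_0}^2N_0=1$, and set
\[
b=g_0,\qquad \tau=t,\qquad \bar\gamma=g_0-2(t-t_0)N_0\dev_{g_0}K_0 .
\]
Then, in suitable coordinates, the vacuum development of $(g_0,K_0)$ is admissible on a neighbourhood of $t_0$.
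\end{proposition}

\begin{proof}
See Appendix~\ref{app:gauge}.
\end{proof}

\subsection{Lagrangian}

Let $v$ be an independent variable standing for $\partial_tz$, and write
\[
X=(z,Y),\qquad Y=(v,w,\nu,\alpha),\qquad \norm{X}^2:=\norm{U}_1^2+\norm{v}_0^2 .
\]
We regard $Y$ as the element $(0,Y)$ when convenient.
To $X$ we associate $\gamma,\varphi,g,N,\beta$ through \eqref{eq:variables}, and
\begin{equation}\label{eq:K}
S:=\dev_\gamma(\partial_t\bar\gamma+v-\Lie_\beta\gamma),\qquad A:=-\tfrac12e^{2\varphi}N^{-1}S,\qquad K:=A+\tfrac13\tau g .
\end{equation}
For a solution satisfying \eqref{eq:gauge}, with $v=\partial_tz$, these are the tensors $A$ and $K$ defined earlier.
Given a smooth function $\varkappa(t)\ge0$, the Lagrangian is
\begin{equation}\label{eq:L}
\cL(t,X):=\int_M\Big[N\big(|A|_g^2+\tfrac23\tau^2\big)-\tfrac43(\partial_t\tau-\beta\cdot\nabla\tau)\Big]\dv_g+\langle R_g,N\rangle-\frac\varkappa2\norm{\DIV z}_0^2 .
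\end{equation}
The formula $R_g=e^{-2\varphi}(R_\gamma-4\Delta_\gamma\varphi-2|\nabla\varphi|_\gamma^2)$ gives
\begin{equation}\label{eq:conformal}
\langle R_g,N\rangle=\langle R_\gamma,e^\alpha\rangle+2\int_Me^\alpha\big(|\nabla\alpha|_\gamma^2-|\nabla\nu|_\gamma^2\big)\dv_\gamma ,
\end{equation}
first for smooth fields and then, by approximation, in $H^1\cap L^\infty$.
Also, $|A|_g^2=|S|_\gamma^2/(4N^2)$ and $(\Lie_\beta\gamma)_{ij}=2(\sym\nabla w)_{ij}-2\Gamma^k_{ij}w_k$.
Hence:
\begin{equation}\label{eq:structure}
\begin{minipage}{0.85\textwidth}
the density of $\cL$ is a polynomial of degree at most two in $(v,\nabla U)$, whose coefficients are smooth functions of $(t,x,U)$.
\end{minipage}
\end{equation}

For any smooth metric, the true mean curvature $\kappa$ of the slices satisfies $N\kappa\dv_g=-(\partial_t-\Lie_\beta)\dv_g$.
Integrating by parts, we see that $\int_I\cL\,dt$ with $v=\partial_tz$ equals, up to terms at the ends of $I$, the action \eqref{eq:EH} plus
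\[
\int_I\Big(\tfrac23\int_MN(\kappa-\tau)^2\dv_g-\tfrac\varkappa2\norm{\DIV z}_0^2\Big)dt .
\]
These additional terms vanish to second order under \eqref{eq:gauge}.
So a vacuum solution $X^\star$ in this gauge is a critical point with respect to \emph{all} variations:
\begin{equation}\label{eq:EL}
D_Y\cL(t,X^\star)Y'=(q,v'),\qquad D_z\cL(t,X^\star)z'=(\partial_tq,z'),
\end{equation}
for all $Y'=(v',w',\nu',\alpha')$ and $z'$, transverse or not.
The momentum $q$ is the smooth section of $\Sz$ given by $(q,v')=-\int_Me^\varphi\langle A,v'\rangle_\gamma\dv_\gamma$.
It depends only on $(g,K)$.

\subsection{Discrete spaces}

Fix an integer $k\ge1$.
We consider finite-dimensional spaces of bounded fields $Z_h\subset H^1(\Sz)$, $W_h\subset W$ and $V_h\subset H^1(M)$, with $1\in V_h$, that have the following properties for some integer $s\ge2$.
\begin{itemize}
\item[(A1)] \emph{Discrete transversality.} $(z,\CK\mu)=0$ for all $z\in Z_h$ and $\mu\in W_h$.
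\item[(A2)] \emph{Approximation.} For each smooth $u$ in $Z$, $W$ or $H^1(M)$, there is $u_h$ in $Z_h$, $W_h$ or $V_h$, respectively, with $\norm{u-u_h}_1+h^{1/2}\norm{u-u_h}_\infty\lesssim h^k\norm{u}_{C^s}$.
\item[(A3)] \emph{Inverse inequalities.} $h^{1/2}\norm{u_h}_\infty\lesssim\norm{u_h}_1\lesssim h^{-1}\norm{u_h}_0$ on the three spaces.
\end{itemize}
Appendix~\ref{app:spaces} verifies these properties for Lagrange elements of degree $k$, with element bubbles for $z$, on every shape-regular quasi-uniform family of tetrahedral meshes.
It also gives spaces with $Z_h\subset Z$, for which the term in $\varkappa$ disappears.
We set $\mathcal Y_h:=Z_h\times W_h\times V_h\times V_h$ and $\mathcal X_h:=Z_h\times\mathcal Y_h$.

\section{Discrete problem and main results}\label{sec:scheme}

The semi-discrete problem is to find $X_h=(z_h,Y_h):I\to\mathcal X_h$ and $p_h:I\to Z_h$ such that
\begin{subequations}\label{eq:scheme}
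\begin{alignat}{2}
D_Y\cL(t,X_h)Y'&=(p_h,v')&\qquad&\forall Y'\in\mathcal Y_h,\label{eq:alg}\\
\partial_tz_h=v_h,\qquad(\partial_tp_h,z')&=D_z\cL(t,X_h)z'&&\forall z'\in Z_h.\label{eq:dyn}
\end{alignat}
\end{subequations}
These are the Euler--Lagrange equations of $\int\cL\,dt$ restricted to the discrete spaces.
At the initial time $t_0$, $z_h$ is the $H^1$-projection of $z^\star$ on $Z_h$ and $p_h$ is the $L^2$-projection of $q$ on $Z_h$.

The fully discrete problem is the midpoint rule on the grid $t_j=t_0+j\Delta t$.
Equations \eqref{eq:scheme} are imposed at $t_{j+1/2}$, with $(z_h,p_h)$ replaced by the average of $(z_h^j,p_h^j)$ and $(z_h^{j+1},p_h^{j+1})$ and its derivative by their difference quotient.
The values $Y_h^j$ at $t_j$ are recovered from \eqref{eq:alg}.
By convention, $\Delta t=0$ denotes the semi-discrete problem.
We write $g_h,N_h,\beta_h,\gamma_h,A_h,K_h$ for the fields associated with $X_h$.

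\begin{theorem}[Preserved structure]\label{thm:structure}
Every solution of \eqref{eq:alg} satisfies the constraints
\begin{alignat}{2}
\langle R_{g_h},N_hf\rangle+\int_MN_hf\big((\tr_{g_h}K_h)^2-|K_h|_{g_h}^2\big)\dv_{g_h}&=0&\quad&\forall f\in V_h,\label{eq:ham}\\
\int_M\big\langle K_h-(\tr_{g_h}K_h)g_h,\Lie_{\xi}g_h\big\rangle_{g_h}\dv_{g_h}&=0&&\forall\xi\in\gamma_h^{-1}W_h.\label{eq:mom}
\end{alignat}
If $\tau=t<0$, $\partial_t\bar\gamma=0$ and $\varkappa=\varkappa_0|t|^{-3}$, every $C^1$ solution of \eqref{eq:scheme} satisfies
\begin{equation}\label{eq:monotone}
\frac{d}{dt}\Big(|t|^3\Vol(g_h)+\tfrac38\varkappa_0\norm{\DIV z_h}_0^2\Big)=-3t^2\int_MN_h|A_h|_{g_h}^2\dv_{g_h}\le0 .
\end{equation}
\end{theorem}

\begin{proof}
We drop the index $h$.
The variation $\nu'=\alpha'=f$ changes $N$ by $Nf$ and leaves $g$ and $S$ unchanged.
Since $|K|_g^2=|A|_g^2+\tau^2/3$, it gives \eqref{eq:ham}.
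The variation $w'=\gamma(\xi,\cdot)$ gives $\int_M(\langle A,\Lie_\xi g\rangle_g+\frac43\xi\cdot\nabla\tau)\dv_g=0$, which is \eqref{eq:mom} after an integration by parts.

For \eqref{eq:monotone}, set $a:=\int_MN|A|_g^2\dv_g$ and $m:=\int_MN\dv_g$.
Testing \eqref{eq:alg} with $(v,w,0,0)$, $(0,0,1,1)$ and $(0,0,0,1)$ gives
\[
(p,v)=2a,\qquad \langle R_g,N\rangle=a-\tfrac23t^2m,\qquad 3a+2t^2m-4\Vol(g)+\langle R_g,N\rangle=0 .
\]
Thus $\Vol(g)=a+\frac13t^2m$ and $H:=(p,v)-\cL=\frac43\Vol(g)+\frac\varkappa2\norm{\DIV z}_0^2$.
By \eqref{eq:scheme},
\[
\frac{dH}{dt}=-\partial_t\cL=-\tfrac43tm+\tfrac12\varkappa'\norm{\DIV z}_0^2 .
\]
As $|t|^3\varkappa$ is constant, $\frac{d}{dt}(|t|^3H)=-4t^2\Vol(g)+\frac43t^4m=-4t^2a$.
\end{proof}

If $\mathcal K=\{0\}$, the test fields in \eqref{eq:mom} range over a full finite element space.
Otherwise, $\dim\mathcal K$ scalar conditions are left out (three on a flat torus).

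\begin{theorem}[Well-posedness and error estimate]\label{thm:error}
Let $X^\star$ be admissible on $I=[t_0,t_1]$, and assume {\rm(A1)--(A3)}.
There is $\varkappa_*$, depending only on $X^\star$ and the gauge data, such that for each $\varkappa\ge\varkappa_*$ the following holds with some $c,h_0>0$.
Let $h\le h_0$, and let
\[
0\le\Delta t\le ch\quad\text{if }k\ge2,\qquad 0\le\Delta t\le ch^{5/4}\quad\text{if }k=1 .
\]
Then the discrete problem has a solution on all of $I$, which is unique among those with $\norm{X_h-X^\star}\le ch^{1/2}$.
At all times (all grid times if $\Delta t>0$),
\begin{equation}\label{eq:estimate}
\norm{g_h-g}_1+\norm{K_h-K}_0+\norm{N_h-N}_1+\norm{\beta_h-\beta}_1\lesssim h^k+\Delta t^2 .
\end{equation}
Near this solution, \eqref{eq:alg} determines $Y_h$ smoothly from $(t,z_h,p_h)$, and \eqref{eq:dyn} is the canonical Hamiltonian system on $Z_h\times Z_h$ generated by $H_h:=(p_h,v_h)-\cL(t,X_h)$.
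In particular, the flow and the midpoint steps are symplectic.
\end{theorem}

\begin{proof}
See Section~\ref{sec:error}.
\end{proof}

For the long-time result, let $b$ be hyperbolic, so that $\mathrm{Ric}_b=-2b$.
Take $\bar\gamma=b$, $\tau=t<0$ and $\varkappa=\varkappa_0|t|^{-3}$.
The limit $t\uparrow0$ is the infinite future.
We use the time $\theta:=-\log|t|$ and the rescaled fields
\[
\hat X:=(z,\,|t|v,\,|t|w,\,\nu-2\theta,\,\alpha-3\theta).
\]
The Milne solution $g=9t^{-2}b$, $N=3t^{-2}$, $\beta=0$ becomes the constant state $\hat X_\infty=(0,0,0,\log3,\log9)$.

\begin{theorem}[Error estimate for all times]\label{thm:milne}
In this setting, let $X^\star$ be admissible on $[t_0,0)$.
Suppose that $\hat X^\star\to\hat X_\infty$ and $\partial_\theta\hat X^\star\to0$ in $C^s(M)$ as $\theta\to\infty$.
If $\varkappa_0$ is large enough and $h$ is small enough, the solution of \eqref{eq:scheme} exists on $[t_0,0)$ and
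\[
\sup_{t_0\le t<0}\Big(t^2\norm{g_h-g}_1+|t|\,\norm{K_h-K}_0\Big)\lesssim\sup_{t_0\le t<0}\tnorm{\hat X_h-\hat X^\star}\lesssim h^k,
\]
where $\tnorm{X}:=\norm{X}+h^{1/2}\norm{U}_\infty$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:milne}.
\end{proof}

\begin{remark}[Spacetimes that approach the Milne model]
Andersson and Moncrief \cite{AM} proved that all data close enough to the Milne data in a high Sobolev norm have a global future development, which converges to the Milne solution after rescaling.
They use harmonic spatial coordinates; the change to \eqref{eq:gauge} is made by the implicit function theorem, as in Appendix~\ref{app:gauge}.
Their theorem is not used below, and Theorem~\ref{thm:milne} does not require the initial data to be small.
\end{remark}

\section{Linear stability}\label{sec:stability}

In this section $I$ is compact, and $\gamma,g,\varphi,N,\beta,K,A,S$ belong to the admissible solution $X^\star$.
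The letters $X=(z,v,w,\nu,\alpha)$ denote a variation.
Let $\cB_t:=D^2\cL(t,X^\star(t))$.
By \eqref{eq:structure}, this symmetric form is bounded for $\norm{\cdot}$ and depends continuously on $t$.
We split a variation as
\[
X=X^++X^-,\qquad X^+:=(0,v,w,0,\alpha),\qquad X^-:=(z,0,0,\nu,0).
\]

\subsection{Ellipticity}

\begin{lemma}[Ellipticity of the spatial gauge]\label{lem:FP}
Let $D_\gamma w:=2\Pi_\gamma\sym\nabla w$. There are $c,C>0$ such that
\[
(D_\gamma w,\CK w)\ge c\norm{w}_1^2-C\norm{w}_0^2\qquad\forall w\in H^1(T^*M).
\]
\end{lemma}

\begin{proof}
By G\aa rding's inequality, it suffices to check positivity when $\nabla w$ is replaced by $\xi\otimes w$.
Choose an orthonormal basis with $\xi=e_1$ and $w=xe_1+ye_2$, and set $r:=\gamma/3$.
Since $D_\gamma w$ is trace-free, the symbol is
\[
|w|^2+(w\cdot\xi)^2-2(w\cdot\xi)\,r(w,\xi)=2(1-r_{11})x^2-2r_{12}xy+y^2 .
\]
The matrix $r$ is positive definite with trace one, so $r_{12}^2<r_{11}r_{22}<1-r_{11}$.
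Hence the symbol is positive definite.
\end{proof}

\begin{lemma}[G\aa rding inequality for the action]\label{lem:garding}
There is $\varkappa_*$ such that, for $\varkappa\ge\varkappa_*$, all $t\in I$ and all $X$ with $(v,\CK w)=0$,
\begin{equation}\label{eq:garding}
\cB_t(X,X^+-X^-)=\cB_t(X^+,X^+)-\cB_t(X^-,X^-)\ge c\norm{X}^2-C\norm{U}_0^2 .
\end{equation}
By {\rm(A1)}, this applies to all $X\in\mathcal X_h$.
\end{lemma}

\begin{proof}
The equality follows from symmetry.
Let $\rho:=(\lambda_1\lambda_2\lambda_3)^{1/2}$ be the density of $\dv_\gamma$, and set $a_1:=\rho e^{3\varphi}/(4N)$ and $a_2:=\rho Ne^\varphi$.
By \eqref{eq:R}, \eqref{eq:L} and \eqref{eq:conformal}, $\cB_t(X,X)=2\int_M\mathfrak q(X)+O(\norm{U}_0\norm{X})$, where
\begin{align*}
\mathfrak q(X):={}&a_1\big|\dev_\gamma\big(v-2\sym\nabla w+\Theta(\nabla z)\big)\big|_\gamma^2-\tfrac\varkappa2|\DIV z|^2\\
&+a_2\big(\cG(\nabla z)-V(\nabla z)\cdot\nabla\alpha+2|\nabla\alpha|_\gamma^2-2|\nabla\nu|_\gamma^2\big).
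\end{align*}
Here $\Theta(\nabla z)_{ij}:=\beta^l(\nabla_iz_{jl}+\nabla_jz_{il}-\nabla_lz_{ij})$, and $\cG(\nabla z)$, $V(\nabla z)$ are $\cG$, $V$ with $\nabla\gamma$ replaced by $\nabla z$.

\emph{The part $X^+$.}
We have $\mathfrak q(X^+)=a_1|\dev_\gamma(v-2\sym\nabla w)|_\gamma^2+2a_2|\nabla\alpha|_\gamma^2$.
Since $\Pi_\gamma\dev_\gamma=\Pi_\gamma$, the first term controls $|v-D_\gamma w|^2$.
Because $(v,\CK w)=0$, Lemma~\ref{lem:FP} gives
\[
c\norm{w}_1^2-C\norm{w}_0^2\le-(v-D_\gamma w,\CK w)\lesssim\norm{v-D_\gamma w}_0\norm{w}_1 .
\]
So $\int_M\mathfrak q(X^+)$ controls $\norm{w}_1^2$, then $\norm{v}_0^2$, and $\norm{\alpha}_1^2$, up to $C\norm{U}_0^2$.

\emph{The part $X^-$.}
In $-\mathfrak q(X^-)$, the field $\nu$ contributes $2a_2|\nabla\nu|_\gamma^2$.
It remains to show that the terms in $z$ are strongly elliptic.
Replace $\nabla z$ by $\xi\otimes\zeta$ with $\tr\zeta=0$.
In a $\gamma$-orthonormal basis, with all contractions taken in that basis,
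\[
\cG=\tfrac12|\zeta\xi|^2-\tfrac14|\xi|^2|\zeta|^2-\tfrac12(\tr_\gamma\zeta)\,\xi\cdot\zeta\xi+\tfrac14|\xi|^2(\tr_\gamma\zeta)^2=\tfrac12\,\xi\cdot(\cof\zeta)\xi ,
\]
by the Cayley--Hamilton theorem.
Now $\xi\cdot(\cof\zeta)\xi=\frac12\epsilon^{ikl}\epsilon^{jmn}\xi_i\xi_j\zeta_{km}\zeta_{ln}$ involves the metric only through its volume form.
Passing to a $b$-orthonormal basis and using $\tr\zeta=0$, we obtain
\begin{equation}\label{eq:cofactor}
-\cG(\xi\otimes\zeta)=\frac{|\xi|^2|\zeta|^2-2|\zeta\xi|^2}{4\rho^2}.
\end{equation}
Suppose first that $\zeta\xi=0$.
Then $\zeta$ is a trace-free matrix on the plane $\xi^\perp$, so $\zeta^2$ is $\frac12|\zeta|^2$ times the projection on this plane.
It follows that
\[
|\Theta(\xi\otimes\zeta)|^2=(\xi\cdot\beta)^2|\zeta|^2+2|\xi|^2|\zeta\beta|^2=|\beta|^2|\xi|^2|\zeta|^2 .
\]
Moreover, $|\dev_\gamma\Theta|_\gamma\le\lambda_1^{-1}|\Theta|$ and $e^{2\varphi}|\beta|^2\le\lambda_1^{-1}|\beta|_g^2$.
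By (H2), for $\xi,\zeta\ne0$,
\[
\frac{a_1|\dev_\gamma\Theta|_\gamma^2}{-a_2\cG}\le\frac{\rho^2}{\lambda_1^3}\frac{|\beta|_g^2}{N^2}\le\frac{\lambda_3^2}{\lambda_1^2}\frac{|\beta|_g^2}{N^2}<1 .
\]
Thus $-a_2\cG-a_1|\dev_\gamma\Theta|_\gamma^2$ is positive on the set where $|\xi|=|\zeta|=1$ and $\zeta\xi=0$.
By compactness, adding $\frac\varkappa2|\zeta\xi|^2$ makes it positive for all unit $\xi$ and $\zeta$, once $\varkappa\ge\varkappa_*$.
G\aa rding's and Young's inequalities conclude the proof.
\end{proof}

From now on, $\varkappa\ge\varkappa_*$.

\subsection{Non-degeneracy}

\begin{lemma}[Uniqueness for the linearised elliptic system]\label{lem:unique}
Let $\mathcal Y:=Z^0\times W\times H^1\times H^1$.
If $Y\in\mathcal Y$ and $\cB_t(Y,Y')=0$ for all $Y'\in\mathcal Y$, then $Y=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:FP}, the form $\int_MF'\cJ(F,w)\dv_g+(\cD(F,w),\CK w')$ satisfies a G\aa rding inequality on $H^1\times W$.
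It is injective by (H1), hence bijective.
Recall that $Z^0=(\CK W)^\perp$ and that $\dev_\gamma$ maps $\Sz$ bijectively onto the $\gamma$-trace-free tensors.
Therefore
\begin{equation}\label{eq:iso}
(v,w,F)\mapsto\big(\sigma,\cJ(F,w)\big),\qquad\sigma:=\dev_\gamma\big(v-\cD(F,w)\big),
\end{equation}
is a bijection from $Z^0\times W\times H^1$ onto the pairs formed by a $\gamma$-trace-free $L^2$ tensor and an element of $H^{-1}$.

Describe $Y$ by $(v,w,F,f)$, where $F=N\nu$ and $f=\alpha-\nu$ are the variations of $N$ and $\varphi$.
Since $D_N\cL=0$ at $X^\star$, the Hessian can be computed in the variables $(v,w,N,\varphi)$.
The variation of $S$ is $\delta S=\sigma+FS/N$.
For a direction $Y'$ with $f'=0$,
\[
D\cL\,Y'=\int_M\Big[\frac{\langle S,\delta'S\rangle_\gamma}{2N}-F'\frac{|S|_\gamma^2}{4N^2}+F'\big(R_g+\tfrac23\tau^2\big)+\tfrac43\beta'\cdot\nabla\tau\Big]\dv_g .
\]
Differentiating in the direction $(v,w,F)$ gives the integrand $\langle\sigma,\sigma'\rangle_\gamma/(2N)$.
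In the direction $f$, $\dv_g$ varies by $3f\dv_g$ and $R_g\dv_g$ by $(fR_g-4\Delta_gf)\dv_g$.
This gives the integrand
\[
\frac{3f}{2N}\langle S,\sigma'\rangle_\gamma+fF'\big(3|A|_g^2+2\tau^2+R_g\big)+4f\beta'\cdot\nabla\tau-4F'\Delta_gf .
\]
By \eqref{eq:constraints}, the bracket equals $4|K|_g^2$. Hence
\begin{equation}\label{eq:hessian}
\cB_t(Y,Y')=\int_M\Big[\frac1{2N}\langle\sigma+3fS,\sigma'\rangle_\gamma+4f\cJ(F',w')\Big]\dv_g\qquad\text{if }f'=0 .
\end{equation}
Since \eqref{eq:iso} is onto, the assumption gives $f=0$ and then $\sigma=0$.
We may now exchange $Y$ and $Y'$ in \eqref{eq:hessian}, and we find $\int_Mf'\cJ(F,w)\dv_g=0$ for all $f'$.
So $\cJ(F,w)=0$, and $Y=0$ because \eqref{eq:iso} is injective.
\end{proof}

\subsection{Positivity of the discrete energy}

On the phase space $\mathcal P_h:=Z_h\times Z_h$, with elements $e=(z,p)$, define
\[
\norm{e}^2:=\norm{z}_1^2+\norm{p}_0^2,\qquad
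\omega(e',e):=(p',z)-(p,z'),\qquad
\norm{e}_\omega:=\sup_{e'\in\mathcal P_h\setminus\{0\}}\frac{\omega(e',e)}{\norm{e'}} .
\]
Then $\norm{e}_\omega^2=\norm{z}_0^2+\sup_{z'\in Z_h\setminus\{0\}}(p,z')^2/\norm{z'}_1^2$, and (A3) gives
\begin{equation}\label{eq:weaknorm}
\norm{e}_\omega\le\norm{e}\lesssim h^{-1}\norm{e}_\omega .
\end{equation}

\begin{lemma}[Discrete stability]\label{lem:stability}
For small $h$ and all $t\in I$,
\begin{equation}\label{eq:infsup}
\norm{Y}\lesssim\sup_{Y'\in\mathcal Y_h\setminus\{0\}}\frac{\cB_t(Y,Y')}{\norm{Y'}}\qquad\forall Y\in\mathcal Y_h .
\end{equation}
For $e=(z,p)\in\mathcal P_h$, let $X=(z,Y)\in\mathcal X_h$ solve $\cB_t(X,Y')=(p,v')$ for all $Y'\in\mathcal Y_h$, and set $Q_t(e):=2(p,v)-\cB_t(X,X)$.
Then
\begin{equation}\label{eq:Q}
Q_t(e)\ge c\norm{e}^2-C\norm{e}_\omega^2 ,
\end{equation}
with $c,C>0$ independent of $h$ and $t$.
\end{lemma}

\begin{proof}
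We first prove a compactness property.
Let $h_j\to0$ and $t_j\to t$, and let $X_j\in\mathcal X_{h_j}$ be bounded with $\norm{z_j}_0\to0$.
Assume that $\cB_{t_j}(X_j,Y'_{h_j})\to0$ for each smooth $Y'\in\mathcal Y$, where $Y'_{h_j}$ is given by (A2).
We claim that $\norm{U_j}_0\to0$.
Indeed, any weak limit point has the form $(0,Y)$.
By (A1) and (A2), its component $v$ is orthogonal to $\CK W$, so $Y\in\mathcal Y$.
It satisfies $\cB_t(Y,Y')=0$ for smooth $Y'$, hence for all $Y'\in\mathcal Y$.
Lemma~\ref{lem:unique} gives $Y=0$, and Rellich's theorem proves the claim.

If \eqref{eq:infsup} fails, there are $h_j\to0$ and $Y_j\in\mathcal Y_{h_j}$ of norm one for which the supremum tends to zero.
The claim gives $\norm{U_j}_0\to0$.
This contradicts \eqref{eq:garding}, since $Y_j^+-Y_j^-\in\mathcal Y_{h_j}$.

For \eqref{eq:Q}, testing with $Y'=X^+$ gives $(p,v)=\cB_t(X,X^+)$. Therefore
\begin{equation}\label{eq:Qsplit}
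Q_t(e)=\cB_t(X,X^+-X^-)\ge c\norm{X}^2-C\norm{U}_0^2 .
\end{equation}
Testing with $Y'=(p,0,0,0)$ gives $\norm{e}\lesssim\norm{X}$.
So it suffices to find $C'$ such that $C\norm{U}_0^2\le\frac c2\norm{X}^2+C'\norm{e}_\omega^2$ for small $h$.
If there is none, we find $h_j\to0$ and $X_j$ with $\norm{X_j}=1$, $\norm{e_j}_\omega\to0$ and $C\norm{U_j}_0^2\ge c/2$.
The fields $v'_{h_j}$ are bounded in $H^1$, so $(p_j,v'_{h_j})\to0$.
This contradicts the claim.
\end{proof}

\section{Error estimate}\label{sec:error}

We first bound the derivatives of the Lagrangian, then eliminate the elliptic unknowns, and finally estimate a relative energy.
Set $\eta:=h^{1/2}$ and $\tnorm{X}:=\norm{X}+\eta\norm{U}_\infty$.
By (A3), $\tnorm{\cdot}$ and $\norm{\cdot}$ are uniformly equivalent on $\mathcal X_h$.

\subsection{Derivatives of the Lagrangian}

\begin{lemma}[Bounds on the derivatives]\label{lem:derivatives}
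Let $\tilde\cL(t,d):=\cL(t,X^\star(t)+d)$.
There is $c_0>0$ such that, for $\tnorm{d}\le c_0\eta$, $i\in\{0,1\}$ and $j\in\{2,3\}$,
\[
|\partial_t^iD^j\tilde\cL(t,d)(d_1,\dots,d_j)|\lesssim\eta^{2-j}\tnorm{d_1}\cdots\tnorm{d_j}.
\]
\end{lemma}

\begin{proof}
Write $u$ for the part $U$ of $d$, and $\pi$ for its part $(v,\nabla U)$.
We have $\norm{u}_\infty\le c_0$, so the metric stays uniformly positive if $c_0$ is small.
By \eqref{eq:structure}, the density of $\tilde\cL$ is a polynomial of degree at most two in $\pi$.
Its coefficients are smooth functions of $(t,x,u)$.

Each term of the derivative is thus the integral of a bounded coefficient times $j+l$ factors.
There is one factor from each $d_m$, and there are $l\le2$ factors $\pi$.
At most two of all these factors are of the type $(v,\nabla U)$.
We estimate two factors in $L^2$, including those of this type, and the others in $L^\infty$.
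The resulting bound is $\eta^{2-j-l}\norm{\pi}_0^l\prod_m\tnorm{d_m}$, and $\norm{\pi}_0\le c_0\eta$.
\end{proof}

In particular, for a $C^1$ curve $d(t)$ in this ball, the linear form $r(t):=D\tilde\cL(t,d(t))-D\tilde\cL(t,0)$ on $\mathcal X_h$ satisfies
\begin{equation}\label{eq:residual}
\norm{r}+\norm{\partial_tr}\lesssim\tnorm{d}+\tnorm{\partial_td}.
\end{equation}

Let $X_I\in\mathcal X_h$ be the componentwise $H^1$-projection of $X^\star$.
Let $p_I$ be the $L^2$-projection of $q$ on $Z_h$, and set $u_I:=(z_I,p_I)$.
The projections commute with $\partial_t$, so $v_I=\partial_tz_I$, and all time derivatives of $u_I$ are bounded in $\mathcal P_h$.
By (A2) and (A3),
\begin{equation}\label{eq:approx}
\tnorm{X_I-X^\star}+\tnorm{\partial_t(X_I-X^\star)}\lesssim h^k .
\end{equation}
Since $k\ge1$, we have $h^k/\eta\to0$ as $h\to0$.

\subsection{Discrete Hamiltonian}

\begin{lemma}[Elimination of the elliptic unknowns]\label{lem:reduction}
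There are $c_1,c_2>0$ such that the following holds for small $h$.
If $e\in\mathcal P_h$ and $\norm{e}\le c_2\eta$, equation \eqref{eq:alg} with $(z_h,p_h)=u_I(t)+e$ has exactly one solution $Y_h=Y_I(t)+Y(t,e)$ with $\norm{Y(t,e)}\le c_1\eta$.
This solution is smooth in $(t,e)$, and
\begin{equation}\label{eq:Y}
\norm{Y(t,e)}+\norm{\partial_tY(t,e)}\lesssim\norm{e}+h^k .
\end{equation}
The function $G(t,e):=H_h(t,u_I(t)+e)$ satisfies
\begin{gather}
\norm{D^2G}+\norm{\partial_tD^2G}+\eta\norm{D^3G}\lesssim1,\label{eq:G1}\\
|D^2G(t,e)(e',e')-Q_t(e')|\lesssim\eta^{-1}(\norm{e}+h^k)\norm{e'}^2,\label{eq:G2}\\
\norm{R}+\norm{\partial_tR}\lesssim h^k,\qquad\text{where }R(t):=DG(t,0)-\omega(\cdot,\partial_tu_I).\label{eq:G3}
\end{gather}
\end{lemma}

\begin{proof}
For $e=(e_z,e_p)$ and $Y\in\mathcal Y_h$, set
\[
\cA(t,e,Y):=(p_I+e_p,v_I+v)-\cL\big(t,X_I+(e_z,Y)\big).
\]
Equation \eqref{eq:alg} reads $D_Y\cA=0$.
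By Lemma~\ref{lem:derivatives} and \eqref{eq:approx}, on a ball of radius comparable to $\eta$,
\begin{equation}\label{eq:A}
\norm{D^2\cA}+\norm{\partial_tD^2\cA}+\eta\norm{D^3\cA}\lesssim1 .
\end{equation}
By \eqref{eq:EL}, \eqref{eq:residual} and \eqref{eq:approx}, the form $D_Y\cA(t,0,0)$ and its time derivative are $O(h^k)$.
Moreover, $D_Y^2\cA$ differs from $-\cB_t$ by $O(\eta^{-1}(\norm{e}+\norm{Y}+h^k))$.
By \eqref{eq:infsup}, it therefore has a uniformly bounded inverse if $c_1$ and $c_2$ are small.

For $c_2\ll c_1\ll1$, the map $Y\mapsto Y+\cB_t^{-1}D_Y\cA(t,e,Y)$ is a contraction of the ball of radius $c_1\eta$.
This gives existence, uniqueness and $\norm{Y}\lesssim\norm{e}+h^k$.
The implicit function theorem gives smoothness, $\norm{D_eY}\lesssim1$, and
\[
\norm{\partial_tY}\lesssim\norm{\partial_tD_Y\cA(t,e,Y)}\lesssim h^k+\norm{e}+\norm{Y}.
\]
This proves \eqref{eq:Y}.

We have $G=\cA(t,e,Y(t,e))$. Hence $DG=D_e\cA$, and $D^2G$ is the Schur complement of $D^2_Y\cA$ in $D^2\cA$.
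Differentiating this Schur complement, and using \eqref{eq:A} and $\norm{\partial_tY}\lesssim\eta$, gives \eqref{eq:G1}.
The form $Q_t$ is the same Schur complement with $D^2\cL$ evaluated at $X^\star$, which gives \eqref{eq:G2}.

Finally, let $d:=X_I-X^\star+Y(t,0)$, and let $v(t,0)$ be the first component of $Y(t,0)$.
Using $v_I=\partial_tz_I$ and \eqref{eq:EL},
\[
R(t)(z',p')=(p',v(t,0))-\big[D_z\tilde\cL(t,d)-D_z\tilde\cL(t,0)\big]z' .
\]
So \eqref{eq:G3} follows from \eqref{eq:residual}, \eqref{eq:approx} and \eqref{eq:Y}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:error}}

Let $u_h:=(z_h,p_h)$.
Since $DH_h(z',p')=(p',v_h)-D_z\cL\,z'$, equation \eqref{eq:dyn} is Hamilton's equation
\[
\omega(\cdot,\partial_tu_h)=DH_h(t,u_h).
\]
Its flow is symplectic, and so is the midpoint rule applied to it.

\emph{Relative energy.}
Set $\delta:=h^k+\Delta t^2$.
For $t$ at distance at least $\Delta t/2$ from the ends of $I$, let $\bar u(t)$ and $\check u(t)$ be the average and the difference quotient of $u_I$ between $t-\Delta t/2$ and $t+\Delta t/2$.
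If $\Delta t=0$, they are $u_I$ and $\partial_tu_I$.
The differences $\bar u-u_I$ and $\check u-\partial_tu_I$, and their time derivatives, are $O(\Delta t^2)$.
Define
\[
\cE(t,e):=H_h(t,\bar u+e)-H_h(t,\bar u)-\omega(e,\check u).
\]
By Lemma~\ref{lem:reduction}, the bounds \eqref{eq:G1} hold for $\cE$ on a ball $\norm{e}\le c_3\eta$.
The form $D\cE(t,0)$ and its time derivative are $O(\delta)$.
If $c_3$ is small, \eqref{eq:Q} and \eqref{eq:G2} give
\[
\cE(t,e)\ge c\norm{e}^2-C\norm{e}_\omega^2-C\delta\norm{e}.
\]
For a large fixed $\Lambda$, the function $E(t,e):=\cE(t,e)+\Lambda(\norm{e}_\omega^2+\delta^2)$ therefore satisfies, on this ball,
\begin{equation}\label{eq:E}
\norm{e}^2+\delta^2\lesssim E\lesssim\norm{e}^2+\delta^2,\qquad|\partial_tE|\lesssim E,\qquad\norm{D\cE}\lesssim E^{1/2}.
\end{equation}

\emph{Semi-discrete scheme.}
The error $e:=u_h-u_I$ vanishes at $t_0$ and solves $\omega(\cdot,\partial_te)=D\cE(t,e)$.
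Testing with $\partial_te$ gives $D\cE(t,e)\partial_te=0$.
The same equation gives $\norm{\partial_te}_\omega\lesssim E^{1/2}$.
Hence $\frac d{dt}E(t,e(t))\lesssim E$, and $\norm{e}\lesssim\delta$ as long as $e$ stays in the ball.
Since $\delta/\eta\to0$, it stays there on all of $I$ for small $h$.

\emph{Fully discrete scheme.}
The error $e^j:=u_h^j-u_I(t_j)$ vanishes for $j=0$.
Its increment $d^j:=e^{j+1}-e^j$ solves
\begin{equation}\label{eq:step}
\omega(\cdot,d^j)=\Delta t\,D\cE\big(t_{j+1/2},e^j+\tfrac12d^j\big).
\end{equation}
Let $E_j:=E(t_{j+1/2},e^j)$, and assume $E_j^{1/2}\le C_*\delta$ for a constant $C_*$ to be chosen.
By \eqref{eq:weaknorm}, equation \eqref{eq:step} is a fixed point problem with Lipschitz constant $O(\Delta t/h)$.
For small $c$ and $h$, it has a unique solution in the ball, and
\[
\norm{d^j}_\omega\lesssim\Delta t\,E_j^{1/2},\qquad\norm{d^j}\lesssim\Delta t\,h^{-1}E_j^{1/2}.
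\]
Testing \eqref{eq:step} with $d^j$ shows that $D\cE(t_{j+1/2},e^j+\frac12d^j)d^j=0$.
Taylor's formula about the midpoint then yields
\[
|\cE(t_{j+1/2},e^{j+1})-\cE(t_{j+1/2},e^j)|\lesssim\eta^{-1}\norm{d^j}^3\lesssim\Delta t^3h^{-7/2}E_j^{3/2}.
\]
Combining this with the bound on $\norm{d^j}_\omega$ and with \eqref{eq:E}, we get
\[
E_{j+1}\le\big(1+C\Delta t+C\Delta t\,\chi\big)E_j,\qquad\chi:=C_*\Delta t^2h^{-7/2}\delta ,
\]
with $C$ independent of $C_*$.
(In the last step, $E_{j+1}$ is evaluated at the time $t_{j+1/2}$.)
Choose $C_*$ so that $e^{2C(t_1-t_0)}E_0\le C_*^2\delta^2$, which is possible because $E_0=\Lambda\delta^2$.
The restriction on $\Delta t$ gives $\chi\le1$ for small $c$ and $h$.
By induction, $\norm{e^j}\lesssim\delta$ for all $j$.

\emph{Conclusion.}
In both cases, \eqref{eq:Y} and \eqref{eq:approx} give $\tnorm{X_h-X^\star}\lesssim\delta$.
The fields $g$, $N$, $\beta$, their gradients, and $K$ are affine in $(v,\nabla U)$ with coefficients that are smooth in $U$.
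Hence \eqref{eq:estimate} holds.

For uniqueness, consider a solution with $\norm{X_h-X^\star}\le c\eta$.
By \eqref{eq:alg} and \eqref{eq:residual}, it satisfies $\norm{p_h-p_I}_0\lesssim c\eta+h^k$.
For small $c$ it thus lies in the balls where uniqueness was proved.\qed

\section{Error estimate for all times}\label{sec:milne}

This section proves Theorem~\ref{thm:milne}.
Inspecting \eqref{eq:L} shows that $\cL(t,X)=e^{3\theta}\cL(-1,\hat X)$.
The rescaling preserves $\mathcal X_h$, since $1\in V_h$.
With $\hat p_h:=t^2p_h$, the scheme becomes the autonomous system
\begin{equation}\label{eq:damped}
D_Y\cL(-1,\hat X_h)Y'=(\hat p_h,v'),\quad
\partial_\theta z_h=\hat v_h,\quad
(\partial_\theta\hat p_h+2\hat p_h,z')=D_z\cL(-1,\hat X_h)z' .
\end{equation}
The exact solution satisfies the same equations.
The Milne solution is admissible: it has $\beta=0$, and in (H1) the first equation gives $F=0$ and the second gives $\CK w'=0$.
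Let $\cB_\infty$ and $Q_\infty$ be the forms of Section~\ref{sec:stability} for this solution at $t=-1$.

\begin{lemma}[Strict positivity at the Milne solution]\label{lem:milne}
If $\varkappa_0$ is large and $h$ is small, then
\[
Q_\infty(z,p)=Q_\infty(z,0)+\tfrac29\norm{p}_0^2,\qquad Q_\infty(z,0)\ge c\norm{z}_1^2 .
\]
\end{lemma}

\begin{proof}
The Milne solution has $S=0$ and $w=0$, so $\cB_\infty$ does not couple $(v,w)$ with $(z,\nu,\alpha)$.
By (A1), the first block is $\frac92\norm{v-2\CK w}_0^2=\frac92(\norm{v}_0^2+4\norm{\CK w}_0^2)$.
This proves the equality.

If the inequality fails, there are $h_j\to0$ and $X_j=(z_j,0,0,\nu_j,\alpha_j)$ of norm one such that
\[
\cB_\infty(X_j,Y')=0\quad\forall Y'\in\mathcal Y_{h_j},\qquad\limsup_j\cB_\infty(X_j,X_j^+-X_j^-)\le0 .
\]
Let $X=(z,Y)$ be a weak limit point.
Then $z\in Z$ and $\cB_\infty(X,Y')=0$ for all $Y'\in\mathcal Y$.
By \eqref{eq:garding} and Rellich's theorem, the quadratic form above is weakly lower semicontinuous.
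Hence $\cB_\infty(X,X^+-X^-)\le0$, and $X\ne0$, again by \eqref{eq:garding}.

For $z\in Z$, the linearisations of $R_\gamma$ and $\dv_\gamma$ at $b$ vanish.
So $\cB_\infty(z,Y')=0$ for all $Y'$, and $Y=0$ by Lemma~\ref{lem:unique}.
On the fields $\hat X_\infty+(z,0)$ with $z\in Z$, the Lagrangian equals $9\int_M(R_\gamma+2)\dv_\gamma$.
Commuting covariant derivatives on the hyperbolic manifold gives $\int_M\nabla_kz_{ij}\nabla^jz^{ik}=3\norm{z}_0^2$, and in particular $\norm{\nabla z}_0^2\ge3\norm{z}_0^2$.
Expanding \eqref{eq:R} to second order, we find
\[
0\ge-\cB_\infty(z,z)=\tfrac92\big(\norm{\nabla z}_0^2-2\norm{z}_0^2\big)\ge\tfrac92\norm{z}_0^2 .
\]
Hence $X=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:milne}]
Let $\varepsilon>0$ be small, and choose $\theta_1$ such that
\[
\norm{\hat X^\star-\hat X_\infty}_{C^s}+\norm{\partial_\theta\hat X^\star}_{C^s}\le\varepsilon\qquad\text{for }\theta\ge\theta_1 .
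\]
Theorem~\ref{thm:error} gives the estimate up to $\theta_1$, for $\varkappa_0$ large.

For $\theta\ge\theta_1$, the Hessian of $\cL(-1,\cdot)$ at $\hat X^\star(\theta)$ is $\cB_\infty+O(\varepsilon)$.
The proofs of Lemmas~\ref{lem:derivatives} and \ref{lem:reduction} thus apply to $\cL(-1,\cdot)$ along $\hat X^\star(\theta)$, with constants independent of $\theta$ and $\varepsilon$.
There are two changes.
In \eqref{eq:G3}, $\partial_tu_I$ is replaced by $\partial_\theta u_I+2(0,p_I)$, in accordance with \eqref{eq:damped}.
Also, $\tilde\cL$ now depends on $\theta$ only through $\hat X^\star$, so the bound on $\partial_\theta D^2\tilde\cL$ gains a factor $\varepsilon$.
Consequently, $\norm{\partial_\theta D^2G}\lesssim\varepsilon+\eta^{-1}(\norm{e}+h^k)$.

Define
\[
\cE(\theta,e):=G(\theta,e)-G(\theta,0)-\omega\big(e,\partial_\theta u_I+2(0,p_I)\big),
\]
and write $Q_\infty(\cdot,\cdot)$ for the symmetric bilinear form of $Q_\infty$.
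For $\norm{e}\le\varepsilon\eta$ and small $h$,
\[
\norm{D\cE(\theta,e)-Q_\infty(e,\cdot)}\lesssim\varepsilon\norm{e}+h^k,\qquad
|\partial_\theta\cE|\lesssim\varepsilon\norm{e}^2+h^k\norm{e}.
\]
The rescaled error $e=(e_z,e_p)$ solves $\omega(\cdot,\partial_\theta e+2(0,e_p))=D\cE(\theta,e)$.
For $a\in(0,1)$, set $E:=\cE+a(e_z,e_p)$.
Testing the error equation with $\partial_\theta e+2(0,e_p)$, with $(0,e_p)$ and with $(e_z,0)$ gives
\[
\frac{dE}{d\theta}=\partial_\theta\cE-(2-a)\,D\cE\,(0,e_p)-a\,D\cE\,(e_z,0)-2a(e_z,e_p).
\]
By Lemma~\ref{lem:milne}, the right-hand side is at most
\[
-\tfrac29\norm{e_p}_0^2-ac\norm{e_z}_1^2+2a\norm{e_z}_0\norm{e_p}_0+C\varepsilon\norm{e}^2+Ch^k\norm{e}.
\]
Fix $a$ small, and then $\varepsilon$ small.
For a large $\Lambda$, the quantity $\tilde E:=E+\Lambda h^{2k}$ is comparable to $\norm{e}^2+h^{2k}$, and
\[
\frac{d\tilde E}{d\theta}\le-c'\tilde E+C'h^{2k}.
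\]
Since $\norm{e(\theta_1)}\lesssim h^k$, we obtain $\norm{e(\theta)}\lesssim h^k$ uniformly in $\theta$, as long as $\norm{e}\le\varepsilon\eta$.
For small $h$ this bound keeps $e$ inside that ball, so the solution is global.
The estimates \eqref{eq:Y} and \eqref{eq:approx} conclude the proof, as in Section~\ref{sec:error}.
\end{proof}

\appendix

\section{Existence of admissible gauges}\label{app:gauge}

\begin{proof}[Proof of Proposition~\ref{prop:gauge}]
The operator $-\Delta_{g_0}+|K_0|_{g_0}^2$ is invertible, and $N_0>0$ by the maximum principle.
Near the initial slice, the development therefore has a smooth foliation by slices of constant mean curvature $t$, with lapse $N_0$ at $t_0$ \cite{MT}.
Let $g(t)$ be the induced metrics in coordinates with zero shift.
The normalised metric $3g/\tr g$ equals $b$ at $t_0$, and its time derivative there is $-2N_0\dev K_0$.
It thus agrees with $\bar\gamma$ to first order.

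For a small one-form $\xi$, let $f_\xi$ be the diffeomorphism $x\mapsto\exp_x\xi^\sharp(x)$, and set
\[
\Phi(t,\xi):=\DIV\Big(\frac{3f_\xi^*g(t)}{\tr f_\xi^*g(t)}-\bar\gamma(t)\Big).
\]
For large $r$, this is a smooth map from a neighbourhood of $(t_0,0)$ in $\mathbb R\times H^{r+2}$ into $H^r\cap\mathcal K^\perp$.
At $(t_0,0)$ we have $\Phi=0$, $\partial_t\Phi=0$ and $D_\xi\Phi=2\DIV\CK$.
By the implicit function theorem, the nearby zeros of $\Phi$ are $\xi=y+\Xi(t,y)$ with $y\in\mathcal K$ and $\Xi\in W$.
The first derivatives of $\Xi$ vanish at $(t_0,0)$.
By elliptic regularity, $\Xi$ is smooth in all variables.

Given a curve $y(t)$ with $y(t_0)=0$, change coordinates by $f_{\xi(t)}$.
Then $z(t)\in Z$, and the new shift is $(df_\xi)^{-1}\partial_tf_\xi$.
The $\mathcal K$-component of $w$ is an affine function of $y'$, which equals $y'$ at $(t_0,0)$.
So the condition $w\in W$ is an ordinary differential equation for $y$, and its solution has $y'(t_0)=0$.

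We have obtained \eqref{eq:gauge} with $\beta(t_0)=0$, so (H2) holds at $t_0$.
In (H1) at $t_0$, the first equation gives $F=0$, since $\nabla\tau=0$.
The second then reads $\DIV\CK w'=0$, so $w'=0$.
Both conditions are open in $t$; for (H1), this follows from the G\aa rding inequality in the proof of Lemma~\ref{lem:unique}.
\end{proof}

\section{Results on discrete spaces}\label{app:spaces}

Fix a smooth triangulation of $M$, that is, a homeomorphism from a Euclidean simplicial complex onto $M$ that is a smooth embedding on each closed simplex.
Let $\mathcal T_h$ be a shape-regular quasi-uniform family of simplicial subdivisions of this complex.
Every orientable three-manifold is parallelisable.
A smooth $b$-orthonormal frame thus identifies one-forms with $\mathbb R^3$-valued functions and sections of $\Sz$ with $\mathbb R^5$-valued functions.

Let $V_h$ be the Lagrange space of degree $k$ on $\mathcal T_h$.
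Let $B_h$ be the span of the products $\psi_TP$, where $\psi_T$ is the product of the barycentric coordinates of $T\in\mathcal T_h$ and $P$ is a polynomial of degree at most $k-1$.
Set
\[
W_h:=V_h^3\cap W,\qquad Z_h:=\{z\in(V_h+B_h)^5:(z,\CK\mu)=0\ \ \forall\mu\in W_h\}.
\]
In computations, the condition defining $Z_h$ can be imposed by a multiplier in $W_h$.

\begin{lemma}[Lagrange elements]
For small $h$, these spaces satisfy {\rm(A1)--(A3)} with $s=k+1$.
\end{lemma}

\begin{proof}
Property (A1) holds by definition.
Property (A3) follows from the usual inverse inequalities and the embedding $H^1\subset L^6$.
For $V_h$, (A2) is given by the Lagrange interpolant $I_h$.
For $W_h$, we subtract from $I_hw$ an element of $I_h\mathcal K$, of size $O(h^{k+1})$, that restores orthogonality to $\mathcal K$.

For $Z_h$, let $\mu\in W_h$.
Freezing the coefficients of $\CK$ on each element, we find a piecewise polynomial $P$ of degree at most $k-1$ with $\norm{\CK\mu-P}_0\lesssim h\norm{\mu}_1$.
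The field $\zeta\in B_h^5$ equal to $\psi_TP$ on each $T$ satisfies
\[
\norm{\zeta}_0\lesssim\norm{P}_0,\qquad(\zeta,\CK\mu)\ge c\norm{P}_0^2-Ch\norm{P}_0\norm{\mu}_1 .
\]
Since $\norm{\mu}_1\lesssim\norm{\CK\mu}_0$, for small $h$ we obtain
\[
\norm{\mu}_1\lesssim\sup_{\zeta\in B_h^5\setminus\{0\}}\frac{(\zeta,\CK\mu)}{\norm{\zeta}_0}.
\]
Given a smooth $z\in Z$, there is therefore $\zeta\in B_h^5$ such that
\[
(\zeta,\CK\mu)=(z-I_hz,\CK\mu)\quad\forall\mu\in W_h,\qquad\norm{\zeta}_0\lesssim h^{k+1}\norm{z}_{C^{k+1}}.
\]
Then $I_hz+\zeta\in Z_h$, and (A2) follows from the inverse inequalities.
\end{proof}

\begin{remark}[Exactly transverse spaces]
On a flat torus, the linearised Cotton operator is the third-order operator that precedes $\DIV$ in the conformal deformation complex \cite{AH}.
By Fourier series, every smooth element of $Z$ is a constant plus the image under this operator of a smooth symmetric tensor.
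Let $Z_h$ consist of the constants and the images of the periodic tensor-product splines of degree $k+3$ and maximal smoothness on a uniform grid.
Then $Z_h\subset Z$ and (A1)--(A3) hold, with the spaces $V_h$ and $W_h$ above and $s$ large enough.
In this case the scheme does not depend on $\varkappa$ and contains no stabilisation parameter.
\end{remark}

\end{document}
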